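\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\LP}{\mathrm{LP}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lang}{\mathcal{L}}
\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\pin}{\mathit{in}}
\newcommand{\pout}{\mathit{out}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dem}{dem}
\DeclareMathOperator{\st}{st}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{construction}{Construction}
\newtheorem{remark}{Remark}

\title{Grammars over the Lambek Calculus with Permutation and Petri Nets:\\ Removing the Linear Restriction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
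\maketitle

\begin{abstract}
Pshenitsyn proved that grammars over the Lambek calculus with permutation ($\LP$-grammars) are equivalent to branching vector addition systems with states and additional memory whose derivations are restricted to have linear size. We show that the restriction can be dropped. The main step is a theorem about ordinary vector addition systems with states: in a fixed system, a shortest run between two configurations has length linear in the distance between them. This proves a conjecture of Jecker. Together with a recent theorem of Bizi\`ere, Leroux and Sutre, it implies that $\LP$-grammars generate exactly the commutative images of Petri net languages without the empty word, whether or not silent transitions are allowed. It also implies that product-free types of depth $2$ suffice for all $\LP$-grammars, which is optimal.
\end{abstract}

\section{Introduction}

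A categorial grammar assigns formulas of a logic to letters and accepts a word when a sequent built from these formulas is provable. Its recognizing power therefore depends on the structural rules of the logic. Grammars over the Lambek calculus \cite{Lambek} generate only context-free languages \cite{Pentus}. When the permutation rule is added, one obtains the calculus $\LP$, whose grammars generate all permutation closures of context-free languages without the empty word \cite{Benthem}.

Pshenitsyn \cite{Psh} showed that $\LP$-grammars generate more than this. He proved that they are equivalent to \emph{lBVASSAM}. These are branching vector addition systems with states \cite{Verma}, with additional memory, in which a vector $v$ is accepted only if it has a derivation of size at most $C|v|$. The linear restriction reflects the logic: a letter contributes one formula of bounded size, and a formula cannot be used twice.

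Bizi\`ere, Leroux and Sutre \cite{BLS} recently proved that every reachability set of a branching system is a section of a reachability set of an ordinary vector addition system with states (VASS). It follows that every language of an $\LP$-grammar is the commutative image of the language of a Petri net with silent transitions. For the converse one needs short runs. Jecker conjectured that in each fixed VASS the length of a shortest run is linear in the size of its source and target. The conjecture is recorded by Draghici, Haase and Ryzhikov \cite{DHR}, who note that it would give a PSPACE upper bound matching their lower bound for fixed VASS. For two counters it follows from flatness \cite{LS}. We know of no earlier proof in general.

We prove the conjecture, with the distance between the configurations in place of their size (Theorem~\ref{th:linear}). From it we deduce that the linear restriction has no effect on the class of generated languages, and that $\LP$-grammars are equivalent to Petri nets (Theorem~\ref{th:main}). We also lower the depth of types in the product-free normal form from $4$, as in \cite{Psh}, to the optimal value $2$. The proof uses compactness and does not give a way to compute the constants.

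The bound on runs comes from a statement about deleting steps from a run, which is an analogue of Hoffman's error bound for linear systems \cite{Hoffman}. Its proof is an induction on the number of counters and uses Rackoff's idea \cite{Rackoff} that a large counter can be ignored. The elimination of branching is taken entirely from \cite{BLS}. The translations between grammars and counter systems adapt those of \cite{Psh} and the Horn encoding of Petri nets in linear logic \cite{Kanovich}.

Section~\ref{sec:prelim} fixes the definitions. Section~\ref{sec:traces} states the deletion theorem and derives the bound on runs. Section~\ref{sec:proof} proves the deletion theorem. Section~\ref{sec:equiv} contains the equivalence theorem and its corollaries, and Section~\ref{sec:concl} lists open questions.

\section{Preliminaries}\label{sec:prelim}

We write $|v|$ for the $\ell_1$-norm of a vector, $v(j)$ for its $j$-th coordinate, $v^+$ for its coordinatewise positive part, and $e_i$ for the unit vectors. A \emph{language} is a set of nonempty finite multisets over $\Sigma=\{a_1,\dots,a_k\}$. Its Parikh image in $\Nat^k$ is denoted by $\pi(\cdot)$.

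\subsection{Lambek Calculus With Permutation}

Types are built from primitive types by $/$ and $\cdot$. A sequent has the form $\Gamma\to C$, where $\Gamma$ is a nonempty multiset of types. The axioms of $\LP$ are $p\to p$ for primitive $p$, and the rules are
\[
\frac{\Pi\to A\quad \Gamma,B\to C}{\Gamma,B/A,\Pi\to C}\qquad
\frac{\Pi,A\to B}{\Pi\to B/A}\qquad
\frac{\Gamma,A,B\to C}{\Gamma,A\cdot B\to C}\qquad
\frac{\Pi\to A\quad \Pi'\to B}{\Pi,\Pi'\to A\cdot B}
\]
with $\Pi,\Pi'$ nonempty. The product-free fragment is $\LP(/)$. A primitive type has \emph{depth} $0$, and the depth of $B/A$ is $\max\{\mathrm{depth}(B),\mathrm{depth}(A)+1\}$.

\begin{definition}
An \emph{$\LP$-grammar} consists of a type $S$ and a finite relation $\triangleright$ between letters and types. It generates a multiset $b_1,\dots,b_n$ if $\LP\vdash A_1,\dots,A_n\to S$ for some types with $b_i\triangleright A_i$.
\end{definition}

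\subsection{Vector Addition Systems and Petri Nets}

A \emph{VASS} has finitely many states and finitely many transitions $(p,a,q)$ with $a\in\mathbb{Z}^d$. Such a transition leads from $p(u)$ to $q(u+a)$ if $u,u+a\in\Nat^d$.

\begin{definition}[\cite{Psh}]
A \emph{BVASSAM} $G$ has finitely many states, an accepting state $s$, dimensions $k\le K$, and finitely many axioms $q(\nu)$, unary rules $p(x+\delta_2)\leftarrow q(x+\delta_1)$ and binary rules $p(x+y)\leftarrow q(x),r(y)$. Here $\nu,\delta_1,\delta_2\in\Nat^K$ are fixed and $x,y$ range over $\Nat^K$.

The set $\Lang(G)$ consists of all $v\in\Nat^k$ such that $s(v,0,\dots,0)$ is derivable. The set $\Lang(G|_C)$, generated by the lBVASSAM $G|_C$, consists of those $v$ for which some such derivation uses at most $C|v|$ axioms and rules. We call $G$ a \emph{VASSAM} if it has no binary rules.
\end{definition}

\begin{theorem}[Bizi\`ere, Leroux, Sutre \cite{BLS}]\label{th:bls}
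For every BVASSAM $G$ there is a VASSAM $H$ with $\Lang(H)=\Lang(G)$.
\end{theorem}

The result is stated in \cite{BLS} as follows: the reachability set of a branching VASS is a projection of the intersection of a VASS reachability set with a semilinear set. Our formulation follows, because a VASSAM can carry out such intersections and projections at the end of a derivation. It subtracts a base and periods from its counters and adds their projections to fresh counters.

\begin{definition}
A \emph{labelled Petri net} has finitely many places, two of which are called $\pin$ and $\pout$, and finitely many transitions $(\alpha,a,\beta)$. Here $a\in\Sigma$, and $\alpha,\beta$ are multisets of places. Such a transition turns a multiset $m+\alpha$ into $m+\beta$. The net generates the nonempty multisets of labels of the firing sequences from $\{\pin\}$ to $\{\pout\}$.
\end{definition}

\section{Traces and Removable Sets}\label{sec:traces}

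Fix a finite set $T$ of \emph{actions}, identified with the basis of $\R^T$, and a linear map $\Delta:\R^T\to\R^d$ with an integer matrix. The vector $\Delta a$ is the \emph{effect} of $a\in T$. We put $\lambda=1+\max_a|\Delta a|$. The induction requires runs that may contain errors.

\begin{definition}
A \emph{trace} $x$ of length $L$ consists of values $x_0,\dots,x_L\in\Nat^d$ and labels $a_1,\dots,a_L\in T\cup\{0\}$. Step $t$ is \emph{blank} if $a_t=0$. The \emph{noise} and the \emph{defect} of $x$ are
\[
n(x)=\sum_t|x_t-x_{t-1}-\Delta a_t|,\qquad \delta(x)=|x_0|+|x_L|+n(x).
\]
A trace is \emph{exact} if it has no blank steps and $\delta(x)=0$. A \emph{window} $W=[s,t]$ is the trace formed by $x_s,\dots,x_t$ and the steps between them. Its length is $|W|=t-s$.
\end{definition}

\begin{definition}
For a set $D$ of non-blank steps put $\Psi_t(D)=\sum_{s\in D,\,s\le t}a_s$. We call $\Psi(D)=\Psi_L(D)$ the \emph{content} of $D$, and $\Delta\Psi_t(D)$ its \emph{offset} at time $t$. If $D$ consists of all non-blank steps, we write $\Psi_t(x)$ and $\Psi(x)$. The set $D$ is \emph{removable} if
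\[
\Delta\Psi(D)=0\qquad\text{and}\qquad \Delta\Psi_t(D)\le x_t\ \text{ for all }t.
\]
\end{definition}

To remove such a set, make its steps blank and subtract its offsets from the values. The result is a trace with the same endpoints and the same defect.

For a subspace $U\subseteq\R^T$, let $U^\Q$ be the least subspace that contains $U$ and is defined by rational equations. Put
\[
\err_U(x)=1+\delta(x)+\dist(\Psi(x),U).
\]
A \emph{random set} is a probability distribution on finitely many sets of steps. A property stated without an expectation is required of every outcome.

\begin{theorem}\label{th:del}
For all $T$, $\Delta$ and $U$ there is a constant $C$ such that every trace $x$ has a random removable set $D$ with
\[
\Psi(D)\in U^\Q,\qquad \E\,\Psi(D)\in U,\qquad |\Psi(x)|-|D|\le C\err_U(x).
\]
\end{theorem}

The application needs only rational $U$, in which case any single outcome will do. Irrational subspaces arise in the induction.

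\begin{theorem}\label{th:linear}
For every VASS there is a constant $C$ such that, if $q(v)$ is reachable from $p(u)$, then it is reachable in at most $C(1+|u-v|)$ steps.
\end{theorem}

\begin{proof}
Insert a new state in the middle of every transition, and represent each state by a counter. As there are now no self-loops, runs correspond to sequences of actions that keep all counters nonnegative. Let $u',v'$ represent the two configurations. Add actions $i^+,i^-$ with effects $e_i,-e_i$, and let $U$ be the rational subspace on which the coordinates $i^+$ and $i^-$ agree for every $i$.

Consider the exact trace that builds $u'$ from $0$ using the actions $i^+$, follows a given run, and clears $v'$ using the actions $i^-$. It has $\err_U\le 3+|u-v|$. Remove a set given by Theorem~\ref{th:del}. This set contains the same number $z(i)$ of actions $i^+$ and $i^-$. So the remaining original actions lead from $u'-z$ to $v'-z$ through nonnegative vectors. Therefore they also lead from $u'$ to $v'$, and their number is at most $C(3+|u-v|)$.
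\end{proof}

In particular, the same linear bound holds for VASSAM: each $v\in\Lang(H)$ has a derivation of size at most $C_H(1+|v|)$. To see this, split every unary rule into a subtraction and an addition.

\section{Proof of the Deletion Theorem}\label{sec:proof}

Let $H(d,r)$ be Theorem~\ref{th:del} for $d$ counters, all $T$ and $\Delta$, and all $U$ of codimension $r$. Let $H(d)$ be the conjunction of these statements over all $r$. We use induction on $d$ and then on $r$.

The idea is as follows. Suppose that we delete a small, evenly spread fraction $\theta$ of the steps after time $s$. The offset at time $t$ is then close to $\theta(x_t-x_s)$. If $x_s(j)$ is large, the $j$-th coordinate of the offset is negative whenever counter $j$ is near zero. So counter $j$ can be ignored, and $H(d-1)$ turns an approximate deletion into an exact one. This handles traces that return close to a large value. In the remaining case the trace contains an excursion that rises from almost zero and falls back, and its two ends need a separate argument.

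We express compactness arguments in the language of nonstandard analysis \cite{Goldblatt}, using transfer, overspill and underspill in an ultrapower. Traces, windows and sets of steps are internal. Sets of actions, subspaces, functionals and constants are standard. ``Finite'' means bounded by a standard number, and $\st$ denotes the standard part. A quantity is $o(M)$ if its ratio to $M$ is infinitesimal, and $O(M)$ if this ratio is finite.

A trace is \emph{expanded} if $x_0=x_L=0$, its non-blank steps have no noise, and each blank step changes the value by some $\pm e_i$. Every trace can be expanded. At each step, first perform the positive part of the noise in unit steps, then the action, and then the negative part. Also build $x_0$ and clear $x_L$ in unit steps. The result has length $|\Psi(x)|+\delta(x)$ and the same defect, and its removable sets are removable in $x$.

\subsection{Sampling and Rounding}

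A \emph{subtrace} $\sigma$ of $x$ has the same length as $x$, satisfies $\sigma_t\le x_t$ for all $t$, and has at each step either the label of $x$ or a blank. A set that is removable in $\sigma$ is removable in $x$.

\begin{lemma}\label{lem:sample}
For all $T,\Delta$ and $\varepsilon>0$ there is $B$ with the following property. If $x$ is an exact trace of length $L$ and $B\le\kappa\le L/B$, then $x$ has a subtrace $\sigma$ with
\[
\delta(\sigma)\le\varepsilon\kappa,\qquad
\bigl|\Psi_t(\sigma)-\tfrac{\kappa}{L}\Psi_t(x)\bigr|\le\varepsilon\kappa\quad\text{for all }t.
\]
\end{lemma}

\begin{proof}
By underspill, we may assume that $p=\kappa/L$ is infinitesimal and $pL$ is infinite, and prove that the errors can be made $o(pL)$. It is enough to estimate $\Psi_t$ at $t=L$, for all $T$. Indeed, we can cut the trace into a large finite number of nearly equal windows and distinguish the actions of different windows.

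We use induction on $d$. For $d=0$, keep $\lfloor p\Psi(x)(a)\rfloor$ occurrences of each action $a$. Let $d>0$. Consider a window $W$ of infinite length whose values are $O(|W|)$. Call it \emph{good} if, for every infinitesimal $p'$ with $p'|W|$ infinite, it has a subtrace $\sigma$ for which
\[
n(\sigma),\qquad \Psi_t(\sigma)-p'\Psi_t(W),\qquad \sigma_t-p'x_t
\]
are all $o(p'|W|)$.

(a) \emph{If some counter $j$ is at least $c|W|$ throughout $W$, with $c>0$ standard, then $W$ is good.} Omit counter $j$, and make the window exact by adding new actions with effects $\pm e_i$ at its ends. Apply the induction hypothesis and restrict the resulting subtrace to $W$. Now restore counter $j$: start it at $p'$ times its initial value, rounded down, and add the effects of the retained actions. Its value is then $p'x_t(j)+o(p'|W|)$, which lies between $0$ and $x_t(j)$.

(b) \emph{If $W$ is a concatenation of finitely many windows, each of which is good or has length $o(|W|)$, then $W$ is good.} On a window of length $o(|W|)$, retain no action and let $\sigma$ be constant, equal to $p'$ times the coordinatewise minimum of $x$, rounded down. On the other windows use their subtraces. At a common endpoint the two values differ by $o(p'|W|)$, and we keep either of them.

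(c) Cut $x$ into \emph{pieces} at the times
\[
t_0=0,\qquad t_{k+1}=t_k+\max\{1,\lfloor|x_{t_k}|/(2d\lambda)\rfloor\}.
\]
Since $x_L=0$, these times do not overshoot $L$. A piece of length $\ell$ starts at a value of norm at most $4d\lambda\ell$. If $\ell>1$, then the largest counter at its start stays at least $\lambda\ell$ throughout the piece.

Fix a standard $K$. In each successive complete group of $K$ pieces, mark the start of a shortest piece. The marks cut $x$ into \emph{blocks} of at most $2K$ pieces. Let $b(W)$ be the sum of the norms of the two end values of a block $W$. Then $\sum_W b(W)\le 8d\lambda L/K$.

By (a) and (b), every block of infinite length is good. Fix a standard $\varepsilon\in(0,1)$. By underspill there is a standard $B$ such that the three errors above can be made at most $\varepsilon p'|W|$ for every block $W$ and every $p'\le 1/B$ with $p'|W|\ge B$.

If $|W|<B^2$, put $p_W=1$ and take the whole block as its subtrace. Otherwise take such a subtrace for $p_W=\max\{p,B/|W|\}$. Reset both end values of each subtrace to $0$. Its defect is then at most $p_W(b(W)+3\varepsilon|W|)$.

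Independently for each block, keep its subtrace with probability $p/p_W$, and otherwise replace it by a blank trace with zero values. The concatenation is a subtrace of $x$. Its expected defect is at most $(8d\lambda/K+3\varepsilon)pL$, and its expected content is within $\varepsilon pL$ of $p\Psi(x)$. A block with $p_W>p$ contributes $O(B^2)$ actions, so the variance of the content is $O(B^2pL)=o((pL)^2)$. By the inequalities of Markov and Chebyshev, some outcome has both errors at most $2(8d\lambda/K+3\varepsilon)pL$. Since $K$ and $\varepsilon$ were arbitrary, the lemma follows.
\end{proof}

We also need many sets that can be deleted independently of each other. The \emph{demand} of a set $D$ is
\[
\dem_t(D)=\bigl(\Delta\Psi_t(D)-(\Delta\Psi(D))^+\bigr)^+.
\]
It vanishes before the first step of $D$ and from its last step on, and its total variation is at most $\lambda|D|$. Call $D$ \emph{admissible} if $\dem_t(D)\le x_t$ for all $t$. Thus removable sets are the admissible sets with $\Delta\Psi(D)=0$.

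A family of disjoint sets is \emph{compatible} if the sum of their demands is at most $x_t$ for all $t$. Its \emph{residual} is the trace obtained by subtracting these demands from the values and making the steps of the members blank. This changes the values, the contents and the defect by at most a constant times the total size of the family.

\begin{construction}[a saturated family]\label{con:sat}
Suppose we are given a window, a finite set $\mathcal T$ of nonzero contents, and a number $K$. Take a maximal compatible family of sets inside the window whose contents belong to $\mathcal T$, each content occurring at most $K$ times. Call a content \emph{saturated} if it occurs exactly $K$ times. By maximality, if an admissible set of the residual lies in the window and has content in $\mathcal T$, then this content is saturated.
\end{construction}

\begin{lemma}\label{lem:round}
Suppose that, for some $B$, every trace with $|\Psi(x)|\ge B\err_U(x)$ has a random nonempty removable set $D$ with $|D|\le B$ and $\E\Psi(D)\in U$. Then Theorem~\ref{th:del} holds for $T,\Delta,U$.
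\end{lemma}

\begin{proof}
Let $\mathcal T$ consist of the nonzero vectors in $\Nat^T\cap\ker\Delta$ of norm at most $B$. Call $\mathcal S\subseteq\mathcal T$ \emph{balanced} if a convex combination of its elements lies in $U$. The coefficient vector of this combination belongs to the rational polyhedral cone $\{c\ge0:\sum_{\xi\in\mathcal S} c_\xi\xi\in U^\Q\}$. It is therefore a positive combination of integer points of this cone.

Hence for each balanced $\mathcal S$ we can fix finitely many nonzero vectors $g_{\mathcal S,i}\in U^\Q$, each a sum of elements of $\mathcal S$ with repetitions, and numbers $p_{\mathcal S,i}\in(0,1]$, such that
\[
\max_i p_{\mathcal S,i}=1,\qquad \sum_i p_{\mathcal S,i}\,g_{\mathcal S,i}\in U.
\]
Let $K$ bound the total number of summands used for any one $\mathcal S$.

Apply Construction~\ref{con:sat} to a whole trace with these $\mathcal T$ and $K$. For a suitable constant $B'$, if $|\Psi(x)|\ge B'\err_U(x)$, then the hypothesis of the lemma applies to the residual. The saturated contents then form a balanced set $\mathcal S$. The union of any subfamily is removable. Thus:
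\begin{quote}
$(*)$ If $|\Psi(x)|\ge B'\err_U(x)$, then for some balanced $\mathcal S$ every sum of vectors $g_{\mathcal S,i}$ with distinct indices is the content of a removable set.
\end{quote}

Fix a functional $f$ that vanishes on $U$. We remove sets in rounds for as long as $(*)$ applies. Let $N_{\mathcal S}$ be the number of rounds in which $\mathcal S$ has been used. We keep the total removed content equal to
\[
\sum_{\mathcal S,i}[N_{\mathcal S}\,p_{\mathcal S,i}]\,g_{\mathcal S,i},
\]
where the brackets round down if $f(g_{\mathcal S,i})\ge0$ and round up otherwise. This is possible by $(*)$, since in one round each coefficient grows by $0$ or $1$. At least one coefficient grows, so the process stops.

The removed content always lies in $U^\Q$, has $f\le0$, and is within a constant distance of $U$. So $\err_U$ never exceeds its initial value by more than a constant. At the end at most $C\err_U(x)$ actions remain, where $C$ does not depend on $f$.

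Consider the finitely many removable sets of $x$ that have content in $U^\Q$ and leave at most $C\err_U(x)$ actions. No functional vanishing on $U$ is positive on all their contents. By the separation theorem, a convex combination of these contents lies in $U$.
\end{proof}

\subsection{Ignoring One Counter}

Fix counters $j_1,\dots,j_q$. A \emph{divided trace} is a trace together with times $0=t_0\le\dots\le t_q=L$. The window $[t_{p-1},t_p]$ is its $p$-th \emph{phase}, and $j_p$ is \emph{free} in this phase. A set $D$ is \emph{nearly removable} if $\Delta\Psi(D)=0$ and, in each phase, the inequality $\Delta\Psi_t(D)\le x_t$ holds in all coordinates except possibly the free one.

\begin{lemma}\label{lem:phases}
Assume $H(d-1)$. Then Theorem~\ref{th:del} holds in dimension $d$ for divided traces and nearly removable sets, with a constant depending on $T,\Delta,U,j_1,\dots,j_q$.
\end{lemma}

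\begin{proof}
Write $v^{(p)}$ for a vector $v$ with coordinate $j_p$ omitted. Build a trace $x'$ with $d-1$ counters as follows. For $p=1,\dots,q$ in turn, it builds $x_{t_{p-1}}^{(p)}$ from $0$ by unit actions, follows the $p$-th phase without its free counter, and clears $x_{t_p}^{(p)}$ by unit actions. Different phases use different copies of all actions. Then $\delta(x')\le\delta(x)$.

A content vector for $x'$ has, for each $p$, a part $y_p\in\R^T$ and parts $l_p,m_p\in\R^{d-1}$ that count the building and clearing actions. Define $U'$ by
\[
\sum_p y_p\in U\cap\ker\Delta,\qquad
l_p=\Bigl(\Delta\sum_{k<p}y_k\Bigr)^{(p)},\qquad
m_p=\Bigl(\Delta\sum_{k\le p}y_k\Bigr)^{(p)}.
\]
We have $|x_t-\Delta\Psi_t(x)|\le\delta(x)$ and $|\Delta\Psi(x)|\le\delta(x)$. Hence $\err_{U'}(x')$ is at most a constant times $\err_U(x)$.

Apply $H(d-1)$ to $x'$ and $U'$, and let $D$ be the part of the resulting set that comes from $x$. Every vector of $(U')^\Q$ satisfies the displayed conditions with $U^\Q$ in place of $U$. So, within the $p$-th phase, the offset in $x'$ equals $(\Delta\Psi_t(D))^{(p)}$. Thus $D$ is nearly removable, and it inherits the other three properties.
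\end{proof}

Sampling lets us replace a large deletion by a finite one of approximately the same shape.

\begin{lemma}\label{lem:small}
Suppose that the conclusion of Theorem~\ref{th:del} holds for $T,\Delta,U$. Then there is a standard $C$, and for each standard $\varepsilon>0$ a standard $\kappa$, with the following property. Every trace $x$ for which $L'=|\Psi(x)|+\delta(x)$ is infinite has a random removable set $D$, with standard probabilities, such that $|D|\le2\kappa$, $\Psi(D)\in U^\Q$, $\E\Psi(D)\in U$, and
\[
\Bigl|\frac{L'}{\kappa}\Psi_t(D)-\Psi_t(x)\Bigr|\le C\bigl(\delta(x)+\dist(\Psi(x),U)\bigr)+\varepsilon L'\quad\text{for all }t.
\]
Under $H(d-1)$, the same holds for divided traces with fixed $j_1,\dots,j_q$ and nearly removable sets.
\end{lemma}

\begin{proof}
Expand $x$, and regard its blank steps as new actions with effects $\pm e_i$. Apply Lemma~\ref{lem:sample} with a small standard $\varepsilon'$ and a large standard $\kappa\ge1/\varepsilon'$. Then regard the new actions as noise again. The resulting subtrace $\sigma$ satisfies
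\[
\err_U(\sigma)\le\frac{\kappa}{L'}\bigl(\delta(x)+\dist(\Psi(x),U)\bigr)+4\varepsilon'\kappa.
\]
Apart from blank steps that change nothing, $\sigma$ is a standard trace. Apply Theorem~\ref{th:del}, or Lemma~\ref{lem:phases}, to it. The resulting set is (nearly) removable in $x$ because $\sigma_t\le x_t$. It omits at most a constant times $\err_U(\sigma)$ of the actions of $\sigma$, which gives the estimate for every $t$.
\end{proof}

\begin{lemma}\label{lem:reserve}
Assume $H(d-1)$. For each subspace $V\subseteq\R^T$ there is a standard $C$ with the following property. Let $M$ be infinite, and let $W=[s,s']$ be a window of a trace with $n(W)=o(M)$. Suppose that $g=\st(x_s/M)$ and $y=\st(\Psi(W)/M)$ exist, and that a standard $\beta$ satisfies
\[
C\dist(y,V)<\beta<|g|/C.
\]
Then there are a standard $\theta>0$ and a random admissible set $D$ inside $W$, with standard probabilities, such that
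\[
\Psi(D)\in V^\Q,\qquad \E\Psi(D)\in V,\qquad |\theta^{-1}\Psi(D)-y|\le\beta.
\]
The size of $D$ has a standard bound depending only on $V,g,y,\beta$.
\end{lemma}

\begin{proof}
Let $j$ be a largest coordinate of $g$. Extend $W$ by new unit actions that build $x_s$ from $0$ and clear $x_{s'}$. Regard the result as a single phase in which $j$ is free. Let $U$ consist of the vectors whose $T$-part lies in $V$. Apply Lemma~\ref{lem:small}, let $D$ be the part of the resulting set inside $W$, and put $\theta=\st(\kappa M/L')$. If $C$ is large and $\varepsilon$ is small, then
\[
|\theta^{-1}\Psi_t(D)-\Psi([s,t])/M|\le\beta/2\qquad(t\in W).
\]

We check that the offset of $D$ is at most $x_t$ throughout $W$, which implies that $D$ is admissible. In the coordinates other than $j$ this holds because the building actions have nonnegative effects. In coordinate $j$ it is clear when $x_t(j)$ is infinite. When $x_t(j)$ is finite, the offset is at most $\theta(-g(j)+\lambda\beta)$. This is negative if $C\ge d\lambda$.
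\end{proof}

\subsection{The Induction Step}

A vector is \emph{lexicographically positive} if it is nonzero and its first nonzero coordinate is positive. Such vectors form a convex set that does not contain $0$.

\begin{lemma}\label{lem:core}
Assume $H(d,r')$ for all $r'<r$, and $H(d-1)$ if $d>0$. Let $w=(w_1,\dots,w_r)$ be linearly independent functionals on $\R^T$. Let $x$ be an expanded trace of infinite length $L$ with $n(x)=o(L)$ and $w(\Psi(x))=o(L)$. Then $x$ has a finite nonempty removable set $D$ for which $w(\Psi(D))$ is not lexicographically positive.
\end{lemma}

\begin{proof}
Suppose that $w(\Psi(D))$ is lexicographically positive for all such $D$. In particular,
\begin{equation}\label{eq:no}
\text{no random finite nonempty removable set has }\E\Psi(D)\in\ker w.
\end{equation}
For a window $W$ we write $w(W)$ for $w(\Psi(W))$, and likewise for other functionals.

\medskip\noindent\textbf{Step 1: an inequality for windows.}
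Let $W=[s,t]$ have infinite length, so that $\delta(W)=n(W)+|x_s|+|x_t|$. Fix $i\le r$. Apply Lemma~\ref{lem:small} to $W$ and the common kernel of $w_1,\dots,w_{i-1}$, which has codimension less than $r$.

Each outcome $D$ is removable in $x$. So $w(\E\Psi(D))$ is zero or lexicographically positive. Its first $i-1$ coordinates vanish, and hence $w_i(\E\Psi(D))\ge0$. Since $\varepsilon$ is arbitrary, we obtain
\[
w_i(W)\ge-C\Bigl(\delta(W)+\sum_{k<i}|w_k(W)|\Bigr)-o(|W|),
\]
with $C$ independent of $W$. Put $\varphi_0=0$ and $\varphi_i=w_i+(1+2C)\varphi_{i-1}$. Using $|a|=a+2\max\{0,-a\}$ and induction on $i$, we get a standard $C_1$ with
\begin{equation}\label{eq:phi}
\sum_{k\le i}|w_k(W)|\le\varphi_i(W)+C_1\delta(W)+o(|W|).
\end{equation}

\medskip\noindent\textbf{Step 2: the values are almost always infinite.}
Suppose that some standard value is taken at least $\alpha L$ times, with $\alpha>0$ standard. Cut $x$ into windows at these times. For a standard content $\xi$, let $p_\xi$ be the standard part of $1/L$ times the number of noise-free windows between consecutive visits that have content $\xi$.

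At least $\alpha L/3$ of the windows between visits have length at most $2/\alpha$, and only $o(L)$ windows contain noise. So some $p_\xi$ is positive. The steps of a noise-free window between visits form a removable set. Hence $w(\xi)$ is lexicographically positive whenever $p_\xi>0$. For $r=0$ this is already a contradiction. Otherwise, let $i$ be least such that $w_i(\xi)\ne0$ for some $\xi$ with $p_\xi>0$. Then
\[
\sum_\xi p_\xi\varphi_i(\xi)=\sum_\xi p_\xi w_i(\xi)>0,
\]
and the series converges because $\sum_\xi p_\xi|\xi|\le1$.

By overspill there is an infinite $N$ such that the windows of length at most $N$ contribute $(\sum_\xi p_\xi\varphi_i(\xi)+o(1))L$ to $\varphi_i(\Psi(x))$. The longer windows have finite end values, so by \eqref{eq:phi} they contribute at least $-o(L)$. This contradicts $\varphi_i(\Psi(x))=o(L)$.

Thus each standard value is taken only $o(L)$ times. In particular, $d>0$. By overspill, fix an infinite $K$ such that $|x_t|\le K^2$ for only $o(L)$ times $t$. Note that $K=o(L)$.

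\medskip\noindent\textbf{Step 3: choosing a scale.}
Apply \eqref{eq:phi} to the windows of length at least $K$, and a trivial bound to the shorter ones. This gives a standard $C_2$ and an infinitesimal $\eta$ such that every window $W=[s,t]$ satisfies
\begin{equation}\label{eq:nu}
|w(W)|\le\nu(W)+b(s)+b(t),
\end{equation}
where
\[
\nu(W)=\varphi_r(W)+C_2n(W)+\eta|W|,\qquad b(t)=C_2(|x_t|+K).
\]
The function $\nu$ is additive, but it may be negative. We replace it by a monotone function. Put
\[
\mu(t)=n([0,t])+\max\sum_k\bigl(\nu([s_k,t_k])-b(s_k)-b(t_k)\bigr),
\]
where the maximum is over all sequences $0\le s_1\le t_1\le s_2\le t_2\le\dots\le t$, including the empty one. By \eqref{eq:nu}, each complementary window $[s,s']$ has $\nu\ge-b(s)-b(s')$. Therefore
\[
\mu(L)\le n(x)+\nu([0,L])+b(0)+b(L)=o(L).
\]
Appending $W=[s,t]$ to an optimal sequence for $\mu(s)$, or leaving that sequence unchanged, shows that
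\begin{equation}\label{eq:mu}
n(W)\le\mu(t)-\mu(s),\qquad |w(W)|\le\mu(t)-\mu(s)+2b(s)+2b(t).
\end{equation}

Next we use the covering argument from the Hardy--Littlewood maximal inequality. Choose an infinitesimal $\eta'>0$ with $\mu(L)=o(\eta'L)$, and consider the windows $W$ on which $\mu$ grows by more than $\eta'|W|$. In a minimal subfamily with the same union, no time belongs to three windows. So this union contains at most $4\mu(L)/\eta'=o(L)$ times. Choose a time $t^*$ outside it with $|x_{t^*}|>K^2$.

Let $c>0$ be a standard constant, to be fixed in Step 4. Among the times with $|x_t|\ge c|t-t^*|$, choose a time $t^\circ$ that maximizes $|x_t|$, and put $M=|x_{t^\circ}|$. Then
\[
K=o(M),\qquad |t^\circ-t^*|\le M/c,\qquad |x_t|\le M+c|t-t^\circ|\ \text{ for all }t.
\]
By the choice of $t^*$, the function $\mu$ grows by $o(M)$ on every window that lies within distance $O(M)$ of $t^\circ$.

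Say that a time $t$ \emph{represents} the real number $\tau=\st((t-t^\circ)/M)$, and put
\[
\gamma(\tau)=\st(x_t/M),\qquad z(\tau)=\st\bigl((\Psi_t(x)-\Psi_{t^\circ}(x))/M\bigr).
\]
These are Lipschitz functions on a closed interval of the real line, possibly unbounded, and $\gamma$ vanishes at its finite endpoints. We have $|\gamma(0)|=1$ and $|\gamma(\tau)|\le1+c|\tau|$. For $\tau\le\tau'$ and $y=z(\tau')-z(\tau)$, the inequalities \eqref{eq:mu} give
\begin{equation}\label{eq:limit}
|y|=\tau'-\tau,\qquad \Delta y=\gamma(\tau')-\gamma(\tau),\qquad |w(y)|\le2C_2(|\gamma(\tau)|+|\gamma(\tau')|).
\end{equation}

\medskip\noindent\textbf{Step 4: the limit path is an excursion.}
Put $V_0=\ker\Delta\cap\ker w$. We claim that, for a constant $C_3$ independent of $c$ and all $\rho>0$,
\begin{equation}\label{eq:pack}
\text{the set }\{\tau:0<|\gamma(\tau)|\le\rho\}\text{ has measure at most }C_3\rho.
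\end{equation}

Consider the numbers $\tau$ with $\rho/2<|\gamma(\tau)|\le\rho$. By \eqref{eq:limit}, the corresponding points $(\gamma(\tau),w(z(\tau)))$ form a set of diameter at most $(2+4C_2)\rho$. For a small constant $\varepsilon_0$, cover this set by cells of diameter $\varepsilon_0\rho$. The number of cells can be bounded independently of $\rho$ and $c$.

Suppose that $\tau$ and $\tau'\ge\tau+\rho$ give points in the same cell. Then $y=z(\tau')-z(\tau)$ has $|y|\ge\rho$, and $\dist(y,V_0)$ is at most a constant times $\varepsilon_0\rho$. If $\varepsilon_0$ is small enough, Lemma~\ref{lem:reserve} applies to the corresponding window with $V=V_0$ and some $\beta<\rho$. Its outcomes are nonempty, and they are removable because $V_0^\Q\subseteq\ker\Delta$. This contradicts \eqref{eq:no}. So each cell is visited only during an interval of length at most $\rho$. Summing over the cells and over $\rho,\rho/2,\rho/4,\dots$ proves \eqref{eq:pack}.

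Now fix $c=1/(2C_3)$. If $\gamma$ has no zero on $[0,\tau]$, then $\tau\le C_3(1+c\tau)$, and so $\tau\le2C_3$. The same holds for negative times. Thus there are real numbers $a<0<b$ such that $\gamma(a)=\gamma(b)=0$ and $\gamma\ne0$ on $(a,b)$. By \eqref{eq:limit},
\begin{equation}\label{eq:closed}
z(b)-z(a)\in V_0.
\end{equation}

\medskip\noindent\textbf{Step 5: substitutes for the two ends.}
By the Arzel\`a--Ascoli theorem, there is a sequence of reals $\rho\to0$ along which both functions
\[
\frac{z(a+\rho\tau)-z(a)}{\rho},\qquad \frac{z(b)-z(b-\rho\tau)}{\rho}\qquad(0\le\tau\le1)
\]
converge uniformly. Call the limits $\hat z$ and $\hat z'$. From now on, $\rho$ ranges over this sequence. We have
\[
\Delta\hat z(\tau)=\lim\gamma(a+\rho\tau)/\rho,\qquad -\Delta\hat z'(\tau)=\lim\gamma(b-\rho\tau)/\rho.
\]
By \eqref{eq:pack}, each of these two functions vanishes only on a set of measure zero.

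We can therefore choose $\tau_1>\tau_2>\dots\to0$ such that the vectors $\Delta\hat z(\tau_k)$ have a common nonempty support $S$ and strictly decrease in every coordinate of $S$. Put
\[
y_k=\hat z(\tau_k)-\hat z(\tau_{k+1}),\qquad u=\hat z(\tau_1)=\sum_ky_k,\qquad V=\operatorname{span}\{y_k:k\ge1\}.
\]
Each $\Delta y_k$ is positive on $S$ and zero elsewhere. The vector $u$ is interior, relative to $V$, to the cone generated by the $y_k$. Otherwise some nonzero functional on $V$ would be nonnegative on all $y_k$ and zero on $u$, and hence zero on all $y_k$. So $u$ is also interior to the cone generated by $y_1,\dots,y_m$ for some $m$.

Fix a sufficiently small $\beta>0$, and then a sufficiently small $\rho_0$ in the sequence. For $k\le m$, consider a window representing $[a+\rho_0\tau_{k+1},\,a+\rho_0\tau_k]$ at the scale $\rho_0M$. Its normalized content is close to $y_k$, and its normalized initial value is close to $\Delta\hat z(\tau_{k+1})\ne0$. Hence Lemma~\ref{lem:reserve} applies with the subspace $V$. It gives random admissible sets whose normalized contents are within $2\beta$ of $y_k$ and whose expected contents lie in $V$. This has two consequences.
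\begin{itemize}
\item The vector $u$ lies in the cone generated by the expected contents, and therefore in the cone generated by the contents of the outcomes.
\item Every outcome $D$ has $\Delta\Psi(D)\ge0$. On $S$ this follows from closeness to $y_k$. Outside $S$ the effect is zero, because $\Psi(D)\in V^\Q$.
\end{itemize}
The same argument for $\hat z'$ gives a number $\tau_1'$ and a vector $u'=\hat z'(\tau_1')$ with $0\ne\Delta u'\le0$. This vector lies in the cone generated by the contents of admissible sets with $\Delta\Psi(D)\le0$.

Choose $a<a'<b'<b$ such that all the windows just used lie strictly between $a'$ and $b'$, and fix times representing $a'$ and $b'$. Let $\mathcal T$ contain all nonzero contents within the size bounds given by Lemma~\ref{lem:reserve}. Apply Construction~\ref{con:sat} between these two times, allowing $\lfloor\sqrt M\rfloor$ sets of each content. The resulting family $\mathcal F$ has total size $o(M)$. So its residual $x'$ has the same limits $\gamma,z$, and the preceding argument applies to $x'$ with the same size bounds. The contents that it produces are saturated.

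We conclude that there are finite sets $Q,Q'\subseteq\Nat^T$ with
\[
\Delta\xi\ge0\ \ (\xi\in Q),\qquad \Delta\xi\le0\ \ (\xi\in Q'),\qquad
u=\sum_{\xi\in Q}c_\xi\xi,\qquad u'=\sum_{\xi\in Q'}c'_\xi\xi,
\]
where $c_\xi,c_\xi'\ge0$, and $\mathcal F$ has infinitely many members of each content in $Q\cup Q'$.

\medskip\noindent\textbf{Step 6: deleting part of the excursion.}
Choose counters $j,j'$ with $(\Delta u)(j)>0$ and $(\Delta u')(j')<0$. Split $[a',b']$ into finitely many closed intervals, on each of which some coordinate of $\gamma$ is positive throughout. Regard the elements of $Q$ and $Q'$ as new actions, and put $T'=T\sqcup Q\sqcup Q'$. Let $h:\R^{T'}\to\R^T$ be the linear map that fixes $T$ and sends each new action to the vector it names. The effects are given by $\Delta h$. Put $U'=h^{-1}(V_0)$. All these data are fixed before we choose $\rho$.

For small $\rho$, let $\alpha=a+\rho\tau_1<a'$ and $\alpha'=b-\rho\tau_1'>b'$, represented by times $s$ and $s'$. Form a trace over $T'$ from the following five parts:
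\begin{enumerate}
\item starting from $0$, perform $\lfloor\rho Mc_\xi\rfloor$ copies of each $\xi\in Q$;
\item make one blank step to $x'_s$;
\item follow $x'$ from $s$ to $s'$;
\item make one blank step to $-\sum_{\xi\in Q'}\lfloor\rho Mc'_\xi\rfloor\Delta\xi$;
\item perform $\lfloor\rho Mc'_\xi\rfloor$ copies of each $\xi\in Q'$, ending at $0$.
\end{enumerate}
Divide this trace into phases. The first phase ends at $a'$ and has $j$ free. The last phase starts at $b'$ and has $j'$ free. The middle phases are the intervals chosen above, each with its positive coordinate free.

Let $e(\rho)$ denote any quantity whose norm is bounded by a standard function of $\rho$ that, divided by $\rho$, tends to $0$. We have
\[
z(\alpha)-z(a)=\rho u+e(\rho),\qquad z(b)-z(\alpha')=\rho u'+e(\rho).
\]
Together with \eqref{eq:closed}, this shows that the defect of the new trace and the distance of its content from $U'$ are both $e(\rho)M$.

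Apply Lemma~\ref{lem:small} for divided traces with $\varepsilon=\rho^2$. Its constant $C$ does not depend on $\rho$. We obtain a random finite nearly removable set $D'$ with $\E\Psi(D')\in U'$. Let $D$ be its part in $[s,s']$. For a standard $\theta>0$ and every $t\in[s,s']$, representing $\tau$, we have
\begin{equation}\label{eq:shape}
\theta^{-1}\Psi_t(D)=z(\tau)-z(\alpha)+e(\rho).
\end{equation}
In particular, $D$ is nonempty when $\rho$ is small.

Replace the new actions in $D'$ by distinct members of $\mathcal F$ with the corresponding contents, and let $D^*$ be the union of these members and $D$. This union is disjoint, since the steps of $\mathcal F$ are blank in $x'$. Thus $\Psi(D^*)=h(\Psi(D'))$, which gives $\Delta\Psi(D^*)=0$ and $\E\Psi(D^*)\in\ker w$.

We show that $D^*$ is removable in $x$ when $\rho$ is small. Its offset vanishes outside $[s,s']$. Let $t\in[s,s']$ represent $\tau$.

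\emph{Case 1: a counter that is not free.} Let $v$ be the sum of the effects of the $Q$-actions in $D'$. Near removability gives $v+\Delta\Psi_t(D)\le x'_t$ in this coordinate. Each member $F$ of $\mathcal F$ has offset at most $(\Delta\Psi(F))^++\dem_t(F)$. The first terms, summed over the members used, equal $v$. So the offset of $D^*$ is at most
\[
x'_t+\sum_{F\in\mathcal F}\dem_t(F)=x_t.
\]

\emph{Case 2: a free counter in which $\gamma(\tau)$ is positive.} The value of this counter is infinite and the offset is finite. This case covers the free counters of all middle phases.

\emph{Case 3: counter $j$ in the first phase, with $\gamma(\tau)(j)=0$.} No step of $\mathcal F$ has occurred yet. By \eqref{eq:shape}, the offset is
\[
\theta\bigl(-\gamma(\alpha)(j)+e(\rho)\bigr)=\theta\bigl(-\rho(\Delta u)(j)+e(\rho)\bigr)<0.
\]

\emph{Case 4: counter $j'$ in the last phase, with $\gamma(\tau)(j')=0$.} All steps of $\mathcal F$ have already occurred, and the total effect of $D^*$ is zero. So the offset is minus the effect of the steps of $D$ after $t$. By \eqref{eq:shape}, it is
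\[
\theta\bigl(-\gamma(\alpha')(j')+e(\rho)\bigr)=\theta\bigl(\rho(\Delta u')(j')+e(\rho)\bigr)<0.
\]

Thus $D^*$ contradicts \eqref{eq:no}.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{th:del})]
Assume $H(d,r')$ for $r'<r$, and $H(d-1)$ if $d>0$. Let $U$ have codimension $r$. It suffices to verify the hypothesis of Lemma~\ref{lem:round}.

If it fails for every standard $B$, then by transfer it fails for an infinite $B$. This gives a trace with $|\Psi(x)|\ge B\err_U(x)$ in which the convex hull $X$ of the contents of the finite nonempty removable sets is disjoint from $U$.

There are independent functionals $w_1,\dots,w_r$ with common kernel $U$ such that $w$ is lexicographically positive on $X$. To find them, choose a nonzero $w_1$ that vanishes on $U$ and is nonnegative on $X$, and repeat inside $\ker w_1$. The expansion of $x$ now contradicts Lemma~\ref{lem:core}.
\end{proof}

\section{Equivalence of LP-Grammars and Petri Nets}\label{sec:equiv}

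\begin{theorem}\label{th:main}
For a language $\Lang$, the following are equivalent:
\begin{enumerate}
\item $\Lang$ is generated by an $\LP$-grammar;
\item $\pi(\Lang)=\Lang(G)\setminus\{0\}$ for a BVASSAM $G$, with no restriction on derivations;
\item $\pi(\Lang)=\Lang(H)\setminus\{0\}$ for a VASSAM $H$, with no restriction on derivations;
\item $\Lang$ is generated by a labelled Petri net;
\item $\Lang$ is generated by an $\LP(/)$-grammar whose types have depth at most $2$.
\end{enumerate}
\end{theorem}

Condition 3 describes the commutative images of the languages of Petri nets with silent transitions, while condition 4 allows no silent transitions. The implication $2\Rightarrow3$ is Theorem~\ref{th:bls}, and $5\Rightarrow1$ is immediate. We prove the other three implications.

\subsection{From LP-Grammars to BVASSAM}

The following is a version of the construction in \cite{Psh}. No estimate of the size of derivations is needed here.

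\begin{construction}[a BVASSAM corresponding to an $\LP$-grammar]\label{con:bvass}
Besides the $k$ output counters, take a counter with unit vector $e_A$ for each subtype $A$ of the grammar. The states are the subtypes, the auxiliary states shown below, and an accepting state $s$. The axioms are $p(e_p)$ for the primitive subtypes $p$. For all subtypes $A\cdot B$, $B/A$ and $C$, take the rules
\begin{gather*}
C(x+e_{A\cdot B})\leftarrow C(x+e_A+e_B),\qquad (A\cdot B)(x+y)\leftarrow A(x),B(y),\\
(B/A)(x+e_C)\leftarrow B(x+e_C+e_A),\qquad [C,B/A](x)\leftarrow C(x+e_B),\\
[C,B/A]'(x+y)\leftarrow[C,B/A](x),A(y),\qquad C(x+e_{B/A})\leftarrow[C,B/A]'(x).
\end{gather*}
Finally, add $s(x)\leftarrow S(x)$, and add $s(x+e_i)\leftarrow s(x+e_A)$ whenever $a_i\triangleright A$.
\end{construction}

\begin{proof}[Proof (of $1\Rightarrow2$)]
The first three displayed rules reproduce the two product rules and the rule that introduces $/$ on the right. The summand $e_C$ in the third rule keeps the antecedent nonempty. The last three displayed rules together reproduce the rule that introduces $/$ on the left. By induction and the subformula property, $C(v)$ is derivable exactly when $v$ encodes a multiset $\Gamma$ of subtypes with $\LP\vdash\Gamma\to C$. The rules for $s$ replace the types in $\Gamma$ by letters to which they are assigned.
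\end{proof}

\subsection{From VASSAM to LP-Grammars}

\begin{proof}[Proof (of $3\Rightarrow4$)]
We first build a net with silent transitions. Its places are the states of $H$, a place $c_i$ for each counter, and new places $\pin,\pout,m,r_1,\dots,r_k$. We identify vectors with multisets of the places $c_i$. The silent transitions are:
\begin{itemize}
\item $\pin\to q+\nu$ for each axiom $q(\nu)$;
\item $q+\delta_1\to p+\delta_2$ for each rule $p(x+\delta_2)\leftarrow q(x+\delta_1)$;
\item $s\to m$ and $m\to\pout$;
\item the \emph{matching} transitions $m+c_i+r_i\to m$ for $i\le k$.
\end{itemize}
The \emph{reading} transition $\emptyset\to r_i$ has label $a_i$. A multiset with Parikh image $v$ is read on some firing sequence from $\{\pin\}$ to $\{\pout\}$ if and only if $v\in\Lang(H)$.

Let $v\in\Lang(H)$ and $n=|v|>0$. By Theorem~\ref{th:linear}, $v$ has a derivation of size at most $Cn$, where the integer $C$ depends only on $H$. Simulate this derivation, move to $m$, perform the $n$ matchings, and move to $\pout$. This takes at most $(C+3)n$ silent steps.

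Starting from the end, cut these steps into $n$ groups of $C+3$ steps, allowing the earliest groups to be shorter or empty. Before the $j$-th group, insert the reading transition required by the $j$-th matching. This matching is followed by $n-j+1$ silent steps, so it lies in the group numbered
\[
n-\Bigl\lfloor\frac{n-j+1}{C+3}\Bigr\rfloor\ge j.
\]
Thus the resulting sequence can be fired.

A reading transition followed by at most $C+3$ silent transitions acts as one labelled transition $(\alpha,a,\beta)$, where $\alpha$ is the least multiset from which the sequence can be fired. The finitely many transitions of this kind form the required net.
\end{proof}

For a multiset $\alpha=\{p_1,\dots,p_n\}$ of primitive types, write $X/\alpha$ for $(\cdots(X/p_1)\cdots)/p_n$, and put $X/\emptyset=X$.

\begin{construction}[an $\LP(/)$-grammar corresponding to a labelled Petri net]\label{con:gram}
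The primitive types are the places and a new type $f$. For each transition $(\alpha,a,\beta)$ put
\[
a\ \triangleright\ (f/(f/\beta))/\alpha.
\]
The distinguished type is $S=(f/(f/\pout))/\pin$. All these types have depth at most $2$.
\end{construction}

\begin{proof}[Proof (of $4\Rightarrow5$)]
Suppose that a firing sequence leads from a multiset $m$ to $\{\pout\}$, and let $\Gamma$ consist of the types of its transitions. We show by induction that $\Gamma,m,f/\pout\to f$ is derivable. For the empty sequence, this sequent is $\pout,f/\pout\to f$. Otherwise, let the first transition turn $m=m'+\alpha$ into $m'+\beta$, and let $\Gamma'$ correspond to the remaining transitions. The induction hypothesis gives
\[
\Gamma',m',f/\pout\to f/\beta.
\]
Introducing divisions on the left gives first $\Gamma',m',f/\pout,f/(f/\beta)\to f$ and then the required sequent. For $m=\{\pin\}$ and nonempty $\Gamma$, we obtain $\Gamma\to S$.

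For the converse, interpret types as sets of multisets over the places, the transitions and a new symbol $\star$. Put $\sem p=\{\{p\}\}$ for each place $p$. Let $\sem f$ consist of all $\star+m+\Theta$ such that the transitions in $\Theta$ can be fired in some order from $m$ to $\{\pout\}$. Put
\[
\sem{B/A}=\{y:y+\sem A\subseteq\sem B\},\qquad \sem{A\cdot B}=\sem A+\sem B.
\]
By induction on derivations, $\LP\vdash A_1,\dots,A_n\to B$ implies $\sem{A_1}+\dots+\sem{A_n}\subseteq\sem B$.

We have $\star\in\sem{f/\pout}$. Moreover, each transition $t=(\alpha,a,\beta)$ belongs to the interpretation of its type. Indeed, if $y+\beta\in\sem f$, then $t+\alpha+y\in\sem f$, because $t$ can be fired first. So if the types of a multiset $\Theta$ of transitions derive $S$, then $\star+\pin+\Theta\in\sem f$. This gives the required firing sequence and completes the proof of Theorem~\ref{th:main}.
\end{proof}

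\subsection{Corollaries}

The linear restriction can be removed without changing the branching system.

\begin{corollary}
For every BVASSAM $G$ there is $C$ such that $\Lang(G|_C)=\Lang(G)\setminus\{0\}$.
\end{corollary}

\begin{proof}
Add an output counter that records the size of a derivation. By Theorem~\ref{th:bls}, some VASSAM generates the pairs $(v,n)$ such that $v$ has a derivation of size $n$ in $G$. Extend it by a new accepting state in which $n$ is decremented one unit at a time, and regard this counter as additional memory. The new VASSAM generates $\Lang(G)$. By Theorem~\ref{th:linear}, it derives each $v\in\Lang(G)$ in at most $C'(1+|v|)$ steps. The number of decrements in such a derivation is the size of a derivation of $v$ in $G$. So $C=2C'$ works.
\end{proof}

The next corollary answers the question in \cite{Psh} of whether the depth of types can be lowered from $4$.

\begin{corollary}
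The least depth at which $\LP(/)$-grammars generate all languages of $\LP$-grammars is $2$.
\end{corollary}

\begin{proof}
Depth $2$ suffices by Theorem~\ref{th:main}. A type of depth at most $1$ has the form $p/\alpha$ with $\alpha$ a multiset of primitive types. By induction on derivations, a multiset of such types derives a primitive type exactly when its members can be arranged into a derivation tree of the context-free rules $p\Rightarrow\alpha$ with that root. A succedent $p/\alpha$ only adds the fixed multiset $\alpha$ to the antecedent. By Parikh's theorem, grammars of depth at most $1$ therefore generate semilinear sets. However, $\{(l,n):n>0,\ l\le n^2\}$ is not semilinear and is the Parikh image of the language of an $\LP$-grammar \cite{Psh}.
\end{proof}

\begin{corollary}
The languages of $\LP$-grammars are closed under erasing letters, provided the empty multiset is discarded. Each of these languages belongs to $\mathrm{NL}$ when multisets are written as words.
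\end{corollary}

\begin{proof}
To erase a letter, let a VASSAM from condition 3 decrement its counter freely at the end, and regard this counter as additional memory. To test membership of a multiset of size $n$, guess a firing sequence of length $n$ in a net from condition 4. Each place holds $O(n)$ tokens, so logarithmic space suffices.
\end{proof}

\begin{corollary}
Reachability in a fixed VASS is in $\mathrm{NL}$ when configurations are written in unary, and in $\mathrm{PSPACE}$ when they are written in binary. For some fixed VASS the binary problem is $\mathrm{PSPACE}$-complete.
\end{corollary}

\begin{proof}
Guess a run within the bound of Theorem~\ref{th:linear}, storing only the current configuration and the number of steps. The lower bound is proved in \cite{DHR}.
\end{proof}

\begin{remark}
Two further questions of \cite{Psh} have negative answers that follow from \cite{BLS} and do not need Theorem~\ref{th:linear}. By \cite{BLS}, reachability sets of branching VASS are almost semilinear. Hence $\Lang(G)$ is a finite union of sets $b+P$, where $P$ is a submonoid of $\Nat^k$.

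For $k=1$, such a union is semilinear. So no $\LP$-grammar generates the multisets over one letter whose sizes are the squares. The class is also not closed under complement. Suppose that the complement of $\{(l,n):n>0,\ l\le n^2\}$ were such a union. One of its sets $b+P$ would contain two points of the form $(n^2+1,n)$, so some $p\in P$ would have $p(2)>0$. Then $b+ip$ would satisfy $l\le n^2$ for large $i$, a contradiction.
\end{remark}

\section{Conclusion}\label{sec:concl}

The characterization of $\LP$-grammars in \cite{Psh} holds without the linear restriction, because every fixed VASS has runs of linear length. Combined with \cite{BLS}, this identifies the recognizing power of $\LP$-grammars with that of Petri nets under the commutative image.

The following questions remain open.
\begin{enumerate}
\item Can the constant in Theorem~\ref{th:linear} be computed from the VASS? Our proof shows only that it exists. For this reason we do not claim that the translation from VASSAM to $\LP$-grammars is effective.
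\item Is there an effective translation of an arbitrary $\LP$-grammar into an $\LP(/)$-grammar of depth $2$?
\item If the constant in Theorem~\ref{th:linear} is computable, how does its least value grow with the size of the VASS in a fixed dimension?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{Benthem} J.~van Benthem. \emph{Language in Action: Categories, Lambdas and Dynamic Logic}. North-Holland, 1991.

\bibitem{BLS} C.~Bizi\`ere, J.~Leroux, G.~Sutre. Bridging the gap between plain VASS and branching VASS. In \emph{FoSSaCS 2026}. Extended version: arXiv:2609.15869.

\bibitem{DHR} A.~Draghici, C.~Haase, A.~Ryzhikov. Reachability in fixed VASS: expressiveness and lower bounds. arXiv:2310.16740, 2023.

\bibitem{Goldblatt} R.~Goldblatt. \emph{Lectures on the Hyperreals}. Springer, 1998.

\bibitem{Hoffman} A.~J.~Hoffman. On approximate solutions of systems of linear inequalities. \emph{Journal of Research of the National Bureau of Standards} 49, 263--265, 1952.

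\bibitem{Kanovich} M.~Kanovich. Petri nets, Horn programs, linear logic and vector games. \emph{Annals of Pure and Applied Logic} 75, 107--135, 1995.

\bibitem{Lambek} J.~Lambek. The mathematics of sentence structure. \emph{American Mathematical Monthly} 65, 154--170, 1958.

\bibitem{LS} J.~Leroux, G.~Sutre. On flatness for 2-dimensional vector addition systems with states. In \emph{CONCUR 2004}.

\bibitem{Pentus} M.~Pentus. Lambek grammars are context free. In \emph{LICS 1993}.

\bibitem{Psh} T.~Pshenitsyn. Grammars over the Lambek calculus with permutation: recognizing power and connection to branching vector addition systems with states. arXiv:2209.08415, 2022. See also: Commutative Lambek grammars, \emph{Journal of Logic, Language and Information} 32, 887--936, 2023.

\bibitem{Rackoff} C.~Rackoff. The covering and boundedness problems for vector addition systems. \emph{Theoretical Computer Science} 6, 223--231, 1978.

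\bibitem{Verma} K.~N.~Verma, J.~Goubault-Larrecq. Karp--Miller trees for a branching extension of VASS. \emph{Discrete Mathematics and Theoretical Computer Science} 7, 217--230, 2005.

\end{thebibliography}

\end{document}
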